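\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[citecolor=blue,colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\haus}{\mathscr{H}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
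\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Hypersurfaces under lower Ricci bounds]{Sobolev inequalities and Allard regularity for hypersurfaces under Ricci curvature lower bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in codimension one, the basic estimates of minimal submanifold theory require only a lower bound on the Ricci curvature of the ambient manifold. For immersed hypersurfaces, with no stability or minimizing assumption:
\begin{itemize}
\item we prove the Michael--Simon Sobolev inequality in its $L^2$ form, also when the ambient manifold is collapsed;
\item we prove that the monotonicity of the area ratios holds on average, up to a dimensional factor;
\item we prove a version of Allard's regularity theorem in balls that are close to Euclidean only in the Gromov--Hausdorff sense;
\item we extend the Bombieri--De Giorgi--Miranda gradient estimate to all manifolds with Ricci curvature bounded below. In particular, entire minimal graphs of linear growth over manifolds with non-negative Ricci curvature have bounded gradient.
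\end{itemize}
The constants depend neither on the sectional curvature nor on the injectivity radius. All the results come from a Bochner inequality for the potential generated by the area measure, which takes the place of Hessian comparison.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Much of the analysis on minimal submanifolds rests on two facts:
\begin{itemize}
\item the monotonicity formula, which leads to the compactness and regularity theorems of Allard \cite{Allard};
\item the Sobolev inequality of Allard and Michael--Simon \cite{Allard,MichaelSimon}, which makes the theory of elliptic equations available on the submanifold.
\end{itemize}
Both are proved by testing the first variation formula with the position vector field. On a Riemannian manifold, this requires a bound for the trace of the Hessian of the squared distance along an arbitrary tangent plane. The sectional curvature provides such a bound, while the Ricci curvature controls only the full trace.

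A theory of minimal hypersurfaces under lower Ricci bounds was started by Mondino--Semola \cite{MondinoSemola} and by Ding \cite{DingArea}. Its goal, as formulated in \cite{MondinoSemola}, is to obtain \textit{effective} estimates, independent of the injectivity radius and of the full curvature tensor. The regularity theorems in these works concern area minimizers, for which comparison with competitors can replace monotonicity. A general minimal hypersurface, for instance one produced by min-max, minimizes only below a scale on which there is no a priori control.

The aim of this paper is to remove the minimizing assumption. We will see that Ricci curvature does control the first variation of a hypersurface, provided that the test vector field is generated by the hypersurface itself.
\medskip

Throughout, $(M,g)$ is a complete connected Riemannian manifold of dimension $N=n+1\ge3$, and $V(x,r)$ is the volume of the ball $B_r(x)$. A \textit{hypersurface} is a smooth immersion $\iota:\Sigma^n\to M$ of a manifold without boundary. It need not be complete, embedded or two-sided. We denote by $H$ its mean curvature vector, by $\nu$ a local unit normal and by $\mu:=\iota_\#\vol_\Sigma$ its area measure. We say that it is \textit{proper in} an open set $U$ if $\iota$ is a proper map from $\Sigma$ to $U$.

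\subsection{The Sobolev inequality}

The following is our main result.

\begin{theorem}\label{thm:sobolev}
Let $\iota:\Sigma^n\to M$ be a hypersurface.
\begin{itemize}
\item[(i)] Assume that $n\ge3$, that $\Ric\ge0$ and that $V(x,r)\ge v\,r^{N}$ for some $v>0$ and all $x\in M$, $r>0$. Then, for every $f\in C_c^\infty(\Sigma)$,
\begin{equation}\label{eq:sobglobal}
\Big(\int_\Sigma\abs{f}^{\frac{2n}{n-2}}\Big)^{\frac{n-2}{n}}\le C(n)\,v^{-\frac2n}\int_\Sigma\big(\abs{\nabla f}^2+\abs{H}^2f^2\big)\,.
\end{equation}
\item[(ii)] Assume only that $\Ric\ge-R^{-2}$, and let $\kappa\ge n$, $\kappa>2$. Then, for every $p\in M$ and every $f\in C_c^\infty(\iota^{-1}(B_R(p)))$,
\begin{equation}\label{eq:soblocal}
\Big(\int_\Sigma\abs{f}^{\frac{2\kappa}{\kappa-2}}\Big)^{\frac{\kappa-2}{\kappa}}\le C(n,\kappa)\,R^2\Big(\frac{R}{V(p,R)}\Big)^{\frac2\kappa}\int_\Sigma\big(\abs{\nabla f}^2+(\abs{H}^2+R^{-2})f^2\big)\,.
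\end{equation}
\end{itemize}
\end{theorem}

The Riemannian versions of the Michael--Simon inequality that we know of use more than Ricci curvature. Hoffman--Spruck \cite{HoffmanSpruck} assume an upper sectional curvature bound and a lower bound on the injectivity radius. Brendle \cite{Brendle} assumes non-negative sectional curvature, a condition relaxed to intermediate Ricci curvatures by Ma--Wu \cite{MaWu} and Wang \cite{Wang}. Under a lower Ricci bound alone, Ding \cite{DingPoincare} obtained Sobolev and Poincar\'e inequalities on minimal graphs, which are area minimizing, with constants depending on a lower volume bound.

Theorem~\ref{thm:sobolev} applies to every immersed hypersurface. Its second part needs no non-collapsing assumption, and is the analogue for hypersurfaces of Saloff-Coste's local Sobolev inequality \cite{SaloffCoste}.

\begin{remark}
The restriction to codimension one is necessary. The Eguchi--Hanson manifold is Ricci flat, has Euclidean volume growth and contains a closed minimal $2$-sphere. In its product with $\R$ one finds a minimal cylinder $S^2\times\R$ of codimension two, on which \eqref{eq:sobglobal} fails.
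\end{remark}

\begin{remark}
The inequalities in \cite{MichaelSimon,HoffmanSpruck,Brendle} hold in the stronger $L^1$ form. We do not prove the $L^1$ inequality under a lower Ricci bound, and we do not know whether it is true. Our constants are not sharp, and our ambient spaces are smooth.
\end{remark}

\subsection{Monotonicity and regularity}

The area ratio suited to possibly collapsed manifolds is
\begin{equation*}
\theta(x,r):=\frac{r\,\mu(B_r(x))}{V(x,r)}\,.
\end{equation*}
The lack of a monotonicity formula is one of the main difficulties pointed out in \cite{MondinoSemola}. For perimeter minimizers in metric cones such a formula was proved in \cite{FMS}. In general we obtain the following substitute.

\begin{theorem}[Monotonicity on average]\label{thm:monotonicity}
Assume that $\Ric\ge-R^{-2}$. Let $\Sigma$ be a hypersurface, proper in $B_{2R}(p)$, with $\abs{H}\le R^{-1}$. Then
\begin{equation}\label{eq:monotonicity}
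\int_{B_R(p)}\theta(x,r)\di\mu(x)\le C(n)\,\theta(p,2R)\,\mu(B_{2R}(p))\,,\quad\text{for every $0<r\le R$}\,.
\end{equation}
\end{theorem}

Near a hyperplane of multiplicity one, the control becomes pointwise and almost sharp. We write $\omega_k$ for the volume of the unit ball of $\R^k$.

\begin{theorem}[$\eps$-regularity]\label{thm:allard}
For every $\eps\in(0,1)$ there is $\delta=\delta(\eps,n)>0$ with the following property. Assume that $\Ric\ge-\delta$ and that $B_2(p)$ is $\delta$-close to $B_2(0)\subset\R^N$ in the Gromov--Hausdorff distance. Let $\Sigma$ be a hypersurface, proper in $B_2(p)$, such that
\begin{equation*}
p\in\iota(\Sigma)\,,\qquad\abs{H}\le\delta\,,\qquad\mu(B_2(p))\le(1+\delta)\,\omega_n2^n\,.
\end{equation*}
Then, for every $x\in\iota(\Sigma)\cap B_1(p)$ and every $0<r\le1/2$:
\begin{itemize}
\item[(i)] $\abs{\mu(B_r(x))-\omega_nr^n}\le\eps\,\omega_nr^n$;
\item[(ii)] there is an $\eps r$-Gromov--Hausdorff approximation from $B_r(x)$ to $B_r(0)\subset\R^N$ that maps $\iota(\Sigma)\cap B_r(x)$ within Hausdorff distance $\eps r$ of $\{x_N=0\}\cap B_r(0)$.
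\end{itemize}
\end{theorem}

By (i), $\Sigma$ is embedded in $B_1(p)$. By (ii) and the Reifenberg theorem for metric spaces \cite[Appendix 1]{CC97}, for small $\eps$ a neighbourhood of $p$ in $\Sigma$ of definite size, with the ambient distance, is bi-H\"older homeomorphic to a Euclidean ball with uniform constants.

For area minimizers these conclusions are due to \cite{MondinoSemola,DingArea}, the former in the generality of non-collapsed $\mathrm{RCD}$ spaces. Theorem~\ref{thm:allard} stands to those results as Allard's theorem stands to De Giorgi's. Its proof relies on a compactness statement, Theorem~\ref{thm:compactness}: if the ambient balls converge to a Euclidean ball, then minimal hypersurfaces with bounded area subconverge to a stationary integral varifold.

\subsection{Minimal graphs}

As an application of Theorem~\ref{thm:sobolev}, we extend the gradient estimate of Bombieri--De Giorgi--Miranda \cite{BDM}.

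\begin{theorem}\label{thm:gradient}
Let $X$ be a complete Riemannian manifold of dimension $n\ge2$ with $\Ric\ge-R^{-2}$. If $h$ is a smooth solution of the minimal surface equation on $B_R(p)\subset X$, then
\begin{equation}\label{eq:gradient}
\abs{\nabla h}(p)\le\exp\Big(C(n)\Big(1+\frac{h(p)-\inf_{B_R(p)}h}{R}\Big)\Big)\,.
\end{equation}
In particular, if $\Ric\ge0$, every entire solution whose negative part grows at most linearly has bounded gradient.
\end{theorem}

To our knowledge, the last statement was previously available only under additional hypotheses: Euclidean volume growth \cite{DingPoincare}, decay conditions on further components of the curvature \cite{DJX,CGMR}, or smallness of the growth rate \cite{DingLiouville}.

\subsection{Outline of the strategy}

Let us neglect regularity issues and lower order terms. Take a minimal hypersurface with a weight $\varphi\ge0$, and treat the measures $\rho=\varphi\mu$ and $T=\varphi\,\nu\otimes\nu\,\mu$ as if they were functions. Let $u$ solve $-\Delta u=\rho$. The first variation formula, tested with $\nabla u$, and the Bochner formula for $u$ add up to
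\begin{equation}\label{eq:formal}
\int_M\abs{\Hess u+T}^2+\big(\rho^2-\abs{T}^2\big)+\Ric(\nabla u,\nabla u)=2\int_\Sigma\ip{\nabla\varphi}{\nabla u}\,.
\end{equation}
Codimension one enters through the identity $\tr T=\rho$. Since $T\ge0$, it gives $\abs{T}\le\rho$. Hence every term on the left hand side of \eqref{eq:formal} has a sign when $\Ric\ge0$.

It follows that $\Hess u=-T$ up to an error controlled in $L^2$. Thus $u$ is almost concave along a typical geodesic, and its slope drops each time the geodesic crosses $\Sigma$. The sum of the drops, which are microscopic quantities, is bounded by the slopes at the two ends, which are macroscopic. Averaging over the geodesic flow compares small and large scales in a single step, so that errors do not accumulate from scale to scale.

For embedded $\Sigma$, \eqref{eq:formal} is the sum of Reilly's formulas \cite{Reilly} on the two sides of $\Sigma$, and the cancellation of the second fundamental form is the observation behind the eigenvalue estimate of Choi--Wang \cite{ChoiWang}. The new points are the choice of a positive single layer potential, the favourable sign of self-intersections, and the use of the resulting almost concavity.

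\subsection*{Organization of the paper}
\begin{itemize}
\item Section~\ref{sec:prelim} contains background material.
\item In Section~\ref{sec:bochner} we prove the main estimates for single layer potentials.
\item Theorems~\ref{thm:sobolev} and~\ref{thm:monotonicity} are proved in Section~\ref{sec:sobolev}, together with a mean value inequality.
\item Section~\ref{sec:regularity} deals with compactness and $\eps$-regularity.
\item Section~\ref{sec:graphs} deals with minimal graphs.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

Unless otherwise stated, $c$ and $C$ are positive constants depending only on $n$, and $\norm{\cdot}$ is the norm of $L^2(M)$. Functions on $M$ are identified with their pull-backs to $\Sigma$. Our sign convention for $H$ is such that
\begin{equation}\label{eq:laplacians}
\Delta_\Sigma w=\Delta w-\Hess w(\nu,\nu)+\ip{H}{\nabla w}\,,\quad\text{for $w\in C^\infty(M)$}\,.
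\end{equation}

\subsection{Volume and heat kernel bounds}

If $\Ric\ge-1$, the Bishop--Gromov inequality gives
\begin{equation}\label{eq:BG}
V(x,r)\ge c\,(r/s)^N\,V(x,s)\,,\quad\text{for $0<r\le s\le8$}\,.
\end{equation}
Moreover, the Li--Yau bound \cite{LiYau} on the heat kernel $k_t$ gives $k_{2t}(x,x)\le Ct^{-N/2}/V(x,1)$ for $t\le1$. Let $P_t$ be the heat semigroup. Since $\norm{k_t(x,\cdot)}^2=k_{2t}(x,x)$, every compactly supported measure $m\ge0$ satisfies
\begin{equation}\label{eq:heat}
\norm{P_tm}\le C\,t^{-N/4}\int V(x,1)^{-1/2}\di m(x)\,,\quad\text{for $0<t\le1$}\,.
\end{equation}

We will use the following iteration lemma, see \cite[Lemma 6.1]{Giusti}.

\begin{lemma}\label{lem:iteration}
Let $J:[a,b]\to[0,\infty)$ be bounded. If $J(s)\le\frac12J(s')+A(s'-s)^{-\gamma}$ whenever $a\le s<s'\le b$, where $A,\gamma>0$, then $J(a)\le C(\gamma)A(b-a)^{-\gamma}$.
\end{lemma}

\subsection{Single layer potentials}\label{subsec:potentials}

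Let $G>0$ be the integral kernel of $(1-\Delta)^{-1}$. On compact sets it is bounded by a multiple of $\dist^{2-N}$. Given a hypersurface and a function $\varphi\in C_c^\infty(\Sigma)$ with $\varphi\ge0$ and $\varphi\not\equiv0$, we set
\begin{equation*}
m:=\iota_\#(\varphi\,\vol_\Sigma)\,,\qquad T:=\iota_\#(\varphi\,\nu\otimes\nu\,\vol_\Sigma)\,,\qquad u:=\int G(\cdot,y)\di m(y)\,.
\end{equation*}
We call $u$ the \textit{potential} of $\varphi$.

\begin{lemma}\label{lem:potential}
The potential $u$ is positive, locally Lipschitz, and belongs to $H^1(M)$. For every continuous $\chi\in H^1(M)$,
\begin{equation}\label{eq:weak}
\int\chi\di m=\int_M\big(\ip{\nabla u}{\nabla\chi}+u\chi\big)\,.
\end{equation}
Moreover $\Hess u=E-T$ in the sense of distributions, for some tensor field $E\in L^2_{\rm loc}$.
\end{lemma}

\begin{proof}
By the trace theorem $m\in H^{-1}(M)$, which gives $u\in H^1(M)$ and \eqref{eq:weak}. For the other claims, a partition of unity reduces us to the case where $\varphi$ is supported in a small embedded piece of $\Sigma$. Let $s$ be the signed distance from this piece, and let $\psi$ be a smooth extension of $\varphi$ supported close to it. Then $\Hess(\abs{s}\psi/2)-T$ is bounded, hence so is $(1-\Delta)(u+\abs{s}\psi/2)$. Therefore $u+\abs{s}\psi/2\in W^{2,q}_{\rm loc}$ for every $q<\infty$.
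\end{proof}

The \textit{energy} of the potential is
\begin{equation*}
I:=\int u\di m=\norm{u}^2+\norm{\nabla u}^2\,.
\end{equation*}
We also introduce the averaged area ratio
\begin{equation*}
\Theta_m(r):=\int\frac{r\,m(B_r(x))}{V(x,r)}\di m(x)\,.
\end{equation*}
Since balls are open, $\Theta_m(r)$ is lower semicontinuous under weak convergence of $m$. By Fatou's lemma,
\begin{equation}\label{eq:smallscale}
\liminf_{r\downarrow0}\Theta_m(r)\ge\frac{\omega_n}{\omega_N}\int_\Sigma\varphi^2\,.
\end{equation}

\subsection{Almost Euclidean balls}\label{subsec:CC}

This subsection and the next one are needed only in Section~\ref{sec:regularity}. Let $M_i$ satisfy $\Ric\ge-\delta_i$ with $\delta_i\downarrow0$, and let $B_2(p_i)\to B_2(0)\subset\R^N$ in the Gromov--Hausdorff sense. We will use the following facts.
\begin{itemize}
\item The volume measures converge to the Lebesgue measure. If $x_i\in B_1(p_i)$ and $r_i\to0$, then $(M_i,r_i^{-1}\dist,x_i)$ converges to $\R^N$. See \cite{Colding,CC97}.
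\item For every $s<2$ there are uniformly Lipschitz harmonic maps $b_i:B_s(p_i)\to\R^N$, converging uniformly to the identity, such that for all $j,k$
\begin{equation}\label{eq:splitting}
\int_{B_s(p_i)}\abs{\ip{\nabla b_i^j}{\nabla b_i^k}-\delta^{jk}}+\abs{\Hess b_i^j}^2+(\Ric+\delta_ig)(\nabla b_i^j,\nabla b_i^j)\to0\,.
\end{equation}
See \cite{CC96,AH18}. The last two terms are obtained from the first one, on a slightly larger ball, by integrating Bochner's formula against a cut-off function with bounded Laplacian.
\item A sequence of functions on $B_s(p_i)$ with bounded $L^2$ norms and total variations has a subsequence converging strongly in $L^1_{\rm loc}$. The total variation is lower semicontinuous under this convergence. See \cite{AH17}.
\end{itemize}

\subsection{Euclidean varifolds}\label{subsec:varifolds}

We recall two theorems of Allard \cite{Allard} about stationary $n$-varifolds in open subsets of $\R^N$, see also \cite{Simon}.

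First, such a varifold is rectifiable if its weight has positive $n$-density almost everywhere.

Second, there is $\eta_0=\eta_0(n)>0$ with the following property. If the varifold is integral, its support contains $0$, and its mass in $B_r(0)$ is at most $(1+\eta_0)\omega_nr^n$, then in a ball of comparable radius it is a $C^{1,\alpha}$ graph of multiplicity one, with scale invariant estimates.

It follows that a stationary integral varifold whose support contains $0$ is a hyperplane of multiplicity one in each of these cases: it is entire and the mass bound above holds for all large $r$; or it is defined in $B_r(0)$ and has mass at most $\omega_nr^n$. In the second case one also uses the equality case of the monotonicity formula.

\section{A Bochner inequality for single layer potentials}\label{sec:bochner}

All the results of the paper are deduced from the next statement. We keep the notation of Subsection~\ref{subsec:potentials}.

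\begin{proposition}\label{prop:main}
Assume that $\Ric\ge-1$. Let $B\ge I$ be a number for which one of the following holds:
\begin{itemize}
\item[(a)] $\int_\Sigma u\,(-\Delta_\Sigma\varphi+\abs{H}^2\varphi)\le B$;
\item[(b)] $\varphi=\eta^2$ with $\eta\in C_c^\infty(\Sigma)$, and $\int_\Sigma u\,(4\abs{\nabla\eta}^2+\abs{H}^2\eta^2)\le B$.
\end{itemize}
Then
\begin{equation}\label{eq:energy}
\int_M\abs{E}^2+(\Ric+g)(\nabla u,\nabla u)+\frac{\abs{\nabla u}^4}{u^2}\le CB\,.
\end{equation}
Moreover, for all $r,t\in(0,1]$,
\begin{align}
\Theta_m(r)&\le CB\,,\label{eq:pairs}\\
I&\le CtB+Ct^{-1-N/2}\Big(\int V(x,1)^{-1/2}\di m(x)\Big)^2\,.\label{eq:lowfrequency}
\end{align}
\end{proposition}

\begin{proof}
We first replace the hypersurface with a smooth average of nearby ones. We then prove \eqref{eq:energy} and \eqref{eq:pairs} for the average, and pass to the limit.
\medskip

\textbf{Step 1.} Regularization.

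Choose compactly supported vector fields $X_1,\dots,X_k$ that span $TM$ near $\iota(\supp\varphi)$. For $a\in\R^k$, let $\Phi_a$ be the time one flow of $\sum a_jX_j$ and set $\iota_a:=\Phi_a\circ\iota$. A subscript $a$ will indicate objects associated with the immersion $\iota_a$ and the same function $\varphi$.

Let $\pi_\eps$ be a smooth probability measure supported in $\{\abs{a}<\eps\}$. The map $(y,a)\mapsto\iota_a(y)$ is a submersion near $\supp\varphi\times\{0\}$. Hence, for small $\eps$,
\begin{equation*}
\int m_a\di\pi_\eps(a)=\rho_\eps\,\vol_M\,,\qquad\int T_a\di\pi_\eps(a)=T_\eps\,\vol_M\,,
\end{equation*}
where $\rho_\eps$ and $T_\eps$ are smooth and compactly supported. By construction,
\begin{equation}\label{eq:T}
T_\eps\ge0\,,\qquad\tr T_\eps=\rho_\eps\,,\qquad\text{hence}\quad\abs{T_\eps}\le\rho_\eps\,.
\end{equation}
Let $u_\eps:=(1-\Delta)^{-1}\rho_\eps$ and $E_\eps:=\Hess u_\eps+T_\eps$. The function $u_\eps$ is smooth and positive, and $u_\eps,\nabla u_\eps,\Delta u_\eps\in L^2(M)$.

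The singularity $\dist^{2-N}$ is uniformly integrable on the hypersurfaces $\iota_a(\supp\varphi)$, so $u_\eps\to u$ locally uniformly. Consequently $\norm{u_\eps}_{H^1}^2=\int u_\eps\rho_\eps\to I$, and $u_\eps\to u$ strongly in $H^1(M)$.

In Steps 2 to 4 we omit the subscript $\eps$, and $o(1)$ refers to the limit $\eps\to0$. We set
\begin{equation*}
F:=\int_M\rho\,\frac{\abs{\nabla u}^2}{u}\,,\qquad Q:=\int_M\frac{\abs{\nabla u}^4}{u^2}\,.
\end{equation*}

\textbf{Step 2.} Bochner formula and first variation.

Let $\chi_j\uparrow1$ be compactly supported cut-off functions with $\abs{\nabla\chi_j}\le1/j$. Integrating Bochner's formula against $\chi_j^2$, we find that $\Hess u\in L^2$ and
\begin{equation}\label{eq:bochner}
\int_M\abs{\Hess u}^2+\Ric(\nabla u,\nabla u)\le\int_M(\Delta u)^2\,.
\end{equation}
By \eqref{eq:laplacians} and an integration by parts on each $\iota_a$,
\begin{equation*}
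D:=\int_M\big(\ip{T}{\Hess u}-\rho\,\Delta u\big)=\int\!\!\int_\Sigma\ip{\nabla^a\varphi+\varphi H_a}{\nabla u}\di\vol_a\di\pi_\eps(a)\,.
\end{equation*}
We expand $\abs{E}^2$ and use \eqref{eq:bochner}, \eqref{eq:T} and the equation $\Delta u+\rho=u$. This gives
\begin{equation}\label{eq:identity}
\int_M\abs{E}^2+\Ric(\nabla u,\nabla u)\le\int_M\big((\Delta u)^2+2\rho\,\Delta u+\abs{T}^2\big)+2D\le\norm{u}^2+2D\,.
\end{equation}

Next we claim that
\begin{equation}\label{eq:D}
2D\le2B+\tfrac12F+o(1)\,.
\end{equation}
In case (a), we integrate by parts the term $\ip{\nabla^a\varphi}{\nabla u}$ and use
\begin{equation*}
2\varphi\ip{H_a}{\nabla u}\le2u\abs{H_a}^2\varphi+\varphi\,\frac{\abs{\nabla u}^2}{2u}\,.
\end{equation*}
In case (b), since $\nabla^a\eta$ is orthogonal to $H_a$, we use
\begin{equation*}
2\ip{2\eta\nabla^a\eta+\eta^2H_a}{\nabla u}\le2u\big(4\abs{\nabla^a\eta}^2+\abs{H_a}^2\eta^2\big)+\varphi\,\frac{\abs{\nabla u}^2}{2u}\,.
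\end{equation*}
In both cases the last term integrates to $F/2$. The remaining terms converge to twice the integral in (a) or (b), because the regularized potentials converge locally uniformly and $\iota_a\to\iota$ smoothly. This proves \eqref{eq:D}.
\medskip

\textbf{Step 3.} Absorbing the term $F$.

We adapt a classical integration by parts for non-negative functions, cf.\ \cite{LionsVillani}. The vector field $W:=\abs{\nabla u}^2\nabla u/u$ satisfies
\begin{equation*}
\dv W=\frac{2E(\nabla u,\nabla u)}{u}-\frac{2T(\nabla u,\nabla u)}{u}+\abs{\nabla u}^2-\rho\,\frac{\abs{\nabla u}^2}{u}-\frac{\abs{\nabla u}^4}{u^2}\,.
\end{equation*}
We integrate against $\chi_j^4$ and discard the second term, which is non-positive. The error due to the cut-off is at most $4j^{-1}\norm{\chi_j^2\abs{\nabla u}^2/u}\norm{\nabla u}$. It follows first that $Q<\infty$, and then that
\begin{equation*}
F+Q\le2\norm{E}\,Q^{1/2}+\norm{\nabla u}^2\,.
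\end{equation*}
By Young's inequality,
\begin{equation}\label{eq:FQ}
F+\tfrac13Q\le\tfrac32\norm{E}^2+\norm{\nabla u}^2\,.
\end{equation}
Combining \eqref{eq:identity}, \eqref{eq:D} and \eqref{eq:FQ}, we obtain
\begin{equation}\label{eq:energyeps}
\tfrac14\norm{E}^2+\int_M(\Ric+g)(\nabla u,\nabla u)\le2B+\tfrac32I+o(1)\le4B
\end{equation}
for small $\eps$. Going back to \eqref{eq:FQ}, we also get $Q\le CB$.
\medskip

\textbf{Step 4.} Averaging over the geodesic flow.

Let $\mathcal L$ be the Liouville measure on the unit tangent bundle $SM$, normalized so that the fibres have mass one. It is invariant under the geodesic flow. For $v\in SM$, let $\gamma_v$ be the geodesic with initial velocity $v$, and set
\begin{equation*}
\tau_r(v):=\int_0^rT(\dot\gamma_v,\dot\gamma_v)\di s\ge0\,.
\end{equation*}
Since $(u\circ\gamma_v)''=(E-T)(\dot\gamma_v,\dot\gamma_v)$, we have
\begin{equation*}
\tau_1(v)\le\abs{\nabla u}(\gamma_v(0))+\abs{\nabla u}(\gamma_v(1))+\int_0^1\abs{E}(\gamma_v(s))\di s\,.
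\end{equation*}
By invariance of $\mathcal L$ and \eqref{eq:energyeps}, it follows that $\int\tau_1^2\di\mathcal L\le CB$.

The interval $[0,1]$ contains $\lfloor1/r\rfloor$ non-overlapping intervals of length $r$, and the integrand defining $\tau_1$ is non-negative. Thus $\tau_1^2$ is at least the sum of the squares of the integrals over these intervals. Using invariance again,
\begin{equation}\label{eq:tau}
\int_{SM}\tau_r^2\di\mathcal L\le CrB\,.
\end{equation}

For every $z\in M$ and $s\in[0,r]$, the image of $SB_{3r}(z)$ under the geodesic flow at time $s$ contains $SB_{2r}(z)$. Since $\tr T=\rho$, this yields
\begin{equation*}
\int_{SB_{3r}(z)}\tau_r\di\mathcal L\ge r\int_{SB_{2r}(z)}T(v,v)\di\mathcal L=\frac rN\int_{B_{2r}(z)}\rho\,.
\end{equation*}
Let $\{z_j\}$ be a maximal $r$-separated subset of $M$. By \eqref{eq:BG}, the balls $B_{3r}(z_j)$ have bounded overlap, and $V(x,r)\ge cV(z_j,3r)$ for $x\in B_r(z_j)$. The Cauchy--Schwarz inequality and \eqref{eq:tau} now give
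\begin{equation}\label{eq:pairseps}
\Theta_{\rho\,\vol_M}(r)\le C\sum_j\frac{r}{V(z_j,3r)}\Big(\int_{B_{2r}(z_j)}\rho\Big)^2\le\frac Cr\sum_j\int_{SB_{3r}(z_j)}\tau_r^2\di\mathcal L\le CB\,.
\end{equation}

\textbf{Step 5.} Conclusion.

We let $\eps\to0$. The tensors $E_\eps$ are bounded in $L^2$ and converge to $E$ as distributions. Hence \eqref{eq:energy} follows from Step 3, lower semicontinuity and Fatou's lemma. Likewise, \eqref{eq:pairs} follows from \eqref{eq:pairseps}.

It remains to prove \eqref{eq:lowfrequency}. By \eqref{eq:energy},
\begin{equation*}
\norm{\nabla u}^2\le\norm{u}\Big(\int_M\frac{\abs{\nabla u}^4}{u^2}\Big)^{1/2}\le C\norm{u}\sqrt B\,.
\end{equation*}
Also $\norm{u}^2\le\norm{u}\sqrt B$, because $I\le B$. On the other hand, the spectral theorem gives $\norm{u-P_tu}\le\sqrt t\,\norm{\nabla u}$ and $\norm{P_tu}\le\norm{P_tm}$. Therefore
\begin{equation*}
I\le C\sqrt B\,\big(\sqrt{tI}+\norm{P_tm}\big)\le\tfrac12I+CtB+Ct^{-1}\norm{P_tm}^2\,,
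\end{equation*}
and we conclude by \eqref{eq:heat}.
\end{proof}

\section{Sobolev inequality and monotonicity}\label{sec:sobolev}

We apply Proposition~\ref{prop:main} with two choices of weight. An eigenfunction leads to Theorem~\ref{thm:sobolev}, and a cut-off function leads to Theorem~\ref{thm:monotonicity}.

\subsection{Faber--Krahn and Sobolev inequalities}

For a relatively compact open set $\Omega\subset\Sigma$, let
\begin{equation*}
\lambda(\Omega):=\inf\Big\{\int_\Sigma\big(\abs{\nabla f}^2+\abs{H}^2f^2\big)\,:\,f\in C_c^\infty(\Omega)\,,\ \int_\Sigma f^2=1\Big\}\,.
\end{equation*}

\begin{theorem}[Faber--Krahn inequality]\label{thm:FK}
If $\Ric\ge-r^{-2}$ and $\lambda(\Omega)<r^{-2}$, then
\begin{equation*}
\int_\Omega\frac{r}{V(x,r)}\di\vol_\Sigma(x)\ge c(n)\,.
\end{equation*}
\end{theorem}

\begin{proof}
By scaling we may assume that $r=1$. Passing to a subdomain, we may also assume that $\Omega$ is connected and has smooth, possibly empty, boundary. Let $f>0$ be the first Dirichlet eigenfunction of $-\Delta_\Sigma+\abs{H}^2$ on $\Omega$, with eigenvalue $\lambda\in[0,1)$.

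For small $\sigma>0$, choose a smooth convex function $\beta$ on $[0,\infty)$ that vanishes near $0$ and satisfies
\begin{equation*}
t-\sigma\le\beta(t)\le t\,,\qquad0\le t\beta'(t)-\beta(t)\le\sigma\,.
\end{equation*}
Then $\varphi:=\beta(f)$ belongs to $C_c^\infty(\Omega)$, and on $\Omega$
\begin{equation*}
-\Delta_\Sigma\varphi+\abs{H}^2\varphi\le\beta'(f)f\,(\lambda-\abs{H}^2)+\abs{H}^2\beta(f)\le\varphi+\sigma\,.
\end{equation*}
As $\sigma\to0$, the potential $u$ of $\varphi$ stays bounded on $\Omega$, while its energy $I$ stays bounded away from zero. We fix $\sigma$ so small that $\sigma\int_\Omega u\le I$. Then condition (a) of Proposition~\ref{prop:main} holds with $B=2I$.

We choose $t=t(n)$ in \eqref{eq:lowfrequency} so small that the term $CtB$ is absorbed into the left hand side. Together with \eqref{eq:smallscale} and \eqref{eq:pairs}, this gives
\begin{equation*}
\int_\Omega\varphi^2\le CI\le C\Big(\int_\Omega\frac{\varphi}{V(\cdot,1)^{1/2}}\Big)^2\le C\int_\Omega\varphi^2\int_\Omega\frac{1}{V(\cdot,1)}\,.\qedhere
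\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sobolev}]
Part (i) follows from part (ii) with $\kappa=n$, by letting $R\to\infty$. To prove (ii), set
\begin{equation*}
\mathcal E(f):=\int_\Sigma\big(\abs{\nabla f}^2+(\abs{H}^2+R^{-2})f^2\big)\,.
\end{equation*}
Let $\Omega\Subset\iota^{-1}(B_R(p))$ be open, and define $r\le R$ by $r^{-2}=\lambda(\Omega)+R^{-2}$. By \eqref{eq:BG}, we have $V(x,r)\ge c(r/R)^NV(p,R)$ on $B_R(p)$. Hence Theorem~\ref{thm:FK} gives
\begin{equation*}
\vol_\Sigma(\Omega)\ge c\Big(\frac rR\Big)^n\frac{V(p,R)}{R}\ge c\Big(\frac rR\Big)^\kappa\frac{V(p,R)}{R}\,.
\end{equation*}
In other words, with $\Lambda:=CR^2(R/V(p,R))^{2/\kappa}$,
\begin{equation}\label{eq:FKform}
\int_\Sigma f^2\le\Lambda\,\vol_\Sigma(\Omega)^{2/\kappa}\,\mathcal E(f)\,,\quad\text{for every $f\in H^1_0(\Omega)$}\,.
\end{equation}

We conclude with the usual truncation argument, see \cite{BCLS}. Let $q:=2\kappa/(\kappa-2)$. Given $f$ as in the statement and $k\in\mathbb Z$, put
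\begin{equation*}
f_k:=\min\{(\abs{f}-2^k)_+,2^k\}\,,\qquad a_k:=\vol_\Sigma(\{\abs{f}>2^k\})\,,\qquad S:=\sum_k2^{qk}a_k\,.
\end{equation*}
Then $\sum_k\mathcal E(f_k)\le\mathcal E(f)$, and $S$ is comparable to $\int_\Sigma\abs{f}^q$. By \eqref{eq:FKform}, $4^ka_{k+1}\le\Lambda a_k^{2/\kappa}\mathcal E(f_k)$. Since $q-2=2q/\kappa$, it follows that
\begin{equation*}
2^{qk}a_{k+1}\le\Lambda\,S^{2/\kappa}\,\mathcal E(f_k)\,.
\end{equation*}
Summing over $k$, we get $S^{2/q}\le2^q\Lambda\,\mathcal E(f)$, which is \eqref{eq:soblocal}.
\end{proof}

\begin{corollary}[Mean value inequality]\label{cor:meanvalue}
Assume that $\Ric\ge-R^{-2}$. Let $\Sigma$ be proper in $B_R(p)$ with $\abs{H}\le R^{-1}$. If $w\ge0$ is smooth on $\Sigma$ and $\Delta_\Sigma w\ge-R^{-2}w$, then
\begin{equation*}
\sup_{\iota^{-1}(B_{R/2}(p))}w\le\frac{CR}{V(p,R)}\int_\Sigma w\,.
\end{equation*}
In particular, if $p\in\iota(\Sigma)$ then $\theta(p,R)\ge c$.
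\end{corollary}

\begin{proof}
We may assume that $R=1$. Inequality \eqref{eq:soblocal} with $\kappa=N$ is a Sobolev inequality for the measure $\vol_\Sigma/V(p,1)$, with a dimensional constant. Moser's iteration, with cut-off functions depending on $\dist(p,\cdot)$, gives
\begin{equation*}
\sup_{B_s(p)}w\le C(s'-s)^{-N/2}\Big(\frac1{V(p,1)}\int_{B_{s'}(p)}w^2\Big)^{1/2}\,,\quad\text{for $\tfrac12\le s<s'\le\tfrac34$}\,.
\end{equation*}
We estimate $w^2\le w\sup_{B_{s'}(p)}w$, and conclude by Young's inequality and Lemma~\ref{lem:iteration}.
\end{proof}

\subsection{Monotonicity on average}

The point of the next lemma is that the energy of the potential is controlled by the area alone.

\begin{lemma}\label{lem:local}
Assume that $\Ric\ge-1$. Let $\Sigma$ be proper in $B_2(p)$, with $\abs{H}\le1$ and $\mu(B_2(p))<\infty$. Let $s_0\in[1,2)$ be such that $\iota(\Sigma)$ meets $B_{s_0}(p)$. Then there is a weight $\varphi$, equal to $1$ on $\iota^{-1}(B_{s_0}(p))$, that satisfies the assumptions of Proposition~\ref{prop:main} with
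\begin{equation*}
B\le C(n,s_0)\,\frac{\mu(B_2(p))^2}{V(p,1)}\,.
\end{equation*}
\end{lemma}

\begin{proof}
Let $s_1:=(s_0+2)/2$ and $s_2:=(s_1+2)/2$. For $s\in[s_1,s_2]$, consider the finite quantity
\begin{equation*}
J(s):=\int_{B_s(p)}\int_{B_s(p)}G(x,y)\di\mu(x)\di\mu(y)\,.
\end{equation*}
Given $s_0\le s<s'\le s_2$ with $s'\ge s_1$, choose $\eta\in C_c^\infty(B_{s'}(p))$ with $0\le\eta\le1$, $\eta=1$ on $B_s(p)$ and $\abs{\nabla\eta}\le2/(s'-s)$. Since $G>0$, the weight $\varphi=\eta^2$ satisfies condition (b), as well as $B\ge I$, with
\begin{equation}\label{eq:Blocal}
B=C(s'-s)^{-2}J(s')\,.
\end{equation}
If $s\ge s_1$, we also have $J(s)\le I$. Applying \eqref{eq:lowfrequency} with $t=c(s'-s)^2$, and using \eqref{eq:BG}, we get
\begin{equation*}
J(s)\le\tfrac12J(s')+C(s'-s)^{-N-2}\,\frac{\mu(B_2(p))^2}{V(p,1)}\,.
\end{equation*}
Lemma~\ref{lem:iteration} gives $J(s_1)\le C(n,s_0)\mu(B_2(p))^2/V(p,1)$. The statement follows from \eqref{eq:Blocal} with $s=s_0$ and $s'=s_1$.
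\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:monotonicity}]
We may assume that $R=1$, that $\mu(B_1(p))>0$ and that $\mu(B_2(p))<\infty$. For $r\ge1/2$ the estimate is immediate from \eqref{eq:BG}. For $r\le1/2$, take the weight given by Lemma~\ref{lem:local} with $s_0=3/2$. The left hand side of \eqref{eq:monotonicity} is at most $\Theta_m(r)$, and we conclude by \eqref{eq:pairs} and \eqref{eq:BG}.
\end{proof}

\section{Regularity theory}\label{sec:regularity}

\subsection{Compactness}

Along a sequence as in Subsection~\ref{subsec:CC}, the Hessians of the harmonic coordinates tend to zero in $L^2$. In principle this says nothing about their restrictions to a hypersurface, which are what the first variation formula involves. The decomposition $T=E-\Hess u$ will allow us to turn integrals on the hypersurface into integrals on the ambient space.

\begin{theorem}\label{thm:compactness}
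Let $M_i$ satisfy $\Ric\ge-\delta_i$ with $\delta_i\downarrow0$, and let $B_2(p_i)\to B_2(0)\subset\R^N$ in the Gromov--Hausdorff sense. Let $\Sigma_i$ be hypersurfaces, proper in $B_2(p_i)$, such that $\abs{H_i}\le\delta_i$ and $\sup_i\mu_i(B_2(p_i))<\infty$.

Then, along a subsequence, $\mu_i$ converges weakly in $B_2(0)$ to the weight $\mu$ of a stationary integral $n$-varifold. Moreover $\iota_i(\Sigma_i)$ converges to $\supp\mu$ in the Kuratowski sense.
\end{theorem}

\begin{proof}
We pass to subsequences without relabelling. Let $\mu$ be the weak limit of $\mu_i$. By Corollary~\ref{cor:meanvalue} and \eqref{eq:BG}, we have $\mu_i(B_r(x))\ge cr^n$ whenever $x\in\iota_i(\Sigma_i)$ and $r<\min\{1,2-\dist(x,p_i)\}$. This implies the Kuratowski convergence. It also shows that $\mu$ has positive lower $n$-density at every point of its support in $B_2(0)$.

We may assume that $\mu\ne0$, and it is enough to work in $B_s(0)$ for a fixed $s<2$ close to $2$. Let $b_i$ be the harmonic maps of Subsection~\ref{subsec:CC}. Let $\varphi_i$ be the weights given by Lemma~\ref{lem:local} with $s_0=s$, and let $u_i$, $T_i$, $E_i$ be the associated objects. By \eqref{eq:energy},
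\begin{equation}\label{eq:uniform}
\sup_i\Big(\norm{u_i}_{H^1}^2+\norm{E_i}^2+\int_{M_i}(\Ric+\delta_ig)(\nabla u_i,\nabla u_i)\Big)<\infty\,.
\end{equation}

\textbf{Step 1.} Convergence of the tangent planes.

Let $\chi_i$ be uniformly bounded and uniformly Lipschitz functions with compact support in $B_s(p_i)$. By \eqref{eq:splitting}, the functions $\chi_i\abs{\ip{\nabla b_i^j}{\nabla b_i^k}-\delta^{jk}}$ tend to zero in $H^1(M_i)$. Hence \eqref{eq:weak} and \eqref{eq:uniform} give
\begin{equation}\label{eq:gram}
\int\chi_i\abs{\ip{\nabla b_i^j}{\nabla b_i^k}-\delta^{jk}}\di\mu_i\to0\,.
\end{equation}
Define $\xi_i:=\di b_i(\nu)\in\R^N$, up to sign. By \eqref{eq:gram}, $\abs{\xi_i}\to1$ locally in $L^1(\Sigma_i)$.

Let $\mathbf V_i$ be the varifold in $\R^N$ obtained by pushing forward the area of $\iota_i^{-1}(B_s(p_i))$ under the map $(b_i,\xi_i^\perp)$. Where $\xi_i=0$ we choose the hyperplane arbitrarily. The $\mathbf V_i$ converge in $B_s(0)$ to a varifold $\mathbf V$ with weight $\mu$.
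\medskip

\textbf{Step 2.} The limit is stationary.

Given $Y\in C_c^\infty(B_s(0);\R^N)$, consider the vector field $Y_i:=\sum_j(Y^j\circ b_i)\nabla b_i^j$. For large $i$ it has compact support in $B_s(p_i)$. Since $b_i$ is harmonic,
\begin{equation}\label{eq:divergence}
\dv_{\Sigma_i}Y_i=\sum_{j,k}\partial_kY^j(b_i)\big(\ip{\nabla b_i^j}{\nabla b_i^k}-\xi_i^j\xi_i^k\big)-\sum_jY^j(b_i)\Hess b_i^j(\nu,\nu)\,.
\end{equation}
The integral over $\Sigma_i$ of the left hand side tends to zero, because $\abs{H_i}\le\delta_i$. By Step 1, the integral of the first sum converges to the first variation $\delta\mathbf V(Y)$.

To deal with the second sum, fix $j$ and write $b=b_i^j$ and $\chi=Y^j\circ b_i$. We use $T_i=E_i-\Hess u_i$, together with the identity $\dv\Hess b=\Ric(\nabla b,\cdot)$ for harmonic functions:
\begin{equation*}
\int_{\Sigma_i}\chi\Hess b(\nu,\nu)=\int_{M_i}\chi\ip{E_i}{\Hess b}+\Hess b(\nabla\chi,\nabla u_i)+\chi\Ric(\nabla b,\nabla u_i)\,.
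\end{equation*}
The first two terms tend to zero by \eqref{eq:splitting} and \eqref{eq:uniform}. So does the third, by the Cauchy--Schwarz inequality for the non-negative form $\Ric+\delta_ig$. Thus $\mathbf V$ is stationary.

By Allard's rectifiability theorem, $\mathbf V$ is a rectifiable varifold. We write $\mu=\vartheta\,\haus^n\llcorner S$, where $\vartheta>0$ and $S$ is rectifiable with unit normal $\nu$.
\medskip

\textbf{Step 3.} The multiplicity is an integer.

Fix a unit vector $e\in\R^N$. Set $b_i^e:=e\cdot b_i$ and $f_i:=\ip{\nabla u_i}{\nabla b_i^e}$. By Lemma~\ref{lem:potential}, $f_i$ has bounded variation in $B_s(p_i)$, and
\begin{equation}\label{eq:Dfi}
Df_i=\big(E_i\nabla b_i^e+\Hess b_i^e\,\nabla u_i\big)\vol_{M_i}-T_i\nabla b_i^e\,.
\end{equation}
The $L^2$ norms and the total variations of the $f_i$ are bounded, so $f_i\to f$ strongly in $L^1_{\rm loc}$.

We test \eqref{eq:Dfi} with the vector fields $Y_i$ of Step 2. Their divergences are uniformly bounded and converge strongly to $\dv Y$, by \eqref{eq:splitting}. The term $\Hess b_i^e\,\nabla u_i$ tends to zero in $L^1$, and $E_i\nabla b_i^e$ is bounded in $L^2$. In the limit,
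\begin{equation*}
Df=Z\di x-(\nu\cdot e)\,\nu\,\vartheta\,\haus^n\llcorner S\,,\quad\text{for some $Z\in L^2$}\,.
\end{equation*}
In particular, the jump of $f$ across $S$ has size $\vartheta\abs{\nu\cdot e}$ at $\haus^n$-almost every point.

Now consider $w_i:=\exp(2\pi\sqrt{-1}\,f_i)$, which converges to $w:=\exp(2\pi\sqrt{-1}\,f)$. At $\haus^n$-almost every point of $\iota_i(\Sigma_i)$, all the sheets passing through the point have the same tangent plane. If their number is $\ell$, then $f_i$ jumps by $\ell\abs{\xi_i\cdot e}$. As $\ell$ is an integer, the jump of $w_i$ is at most $2\pi\ell\,\big|1-\abs{\xi_i\cdot e}\big|$. The chain rule for functions of bounded variation \cite[Section 3.10]{AFP} then gives
\begin{equation*}
\abs{Dw_i}\le2\pi\abs{E_i\nabla b_i^e+\Hess b_i^e\,\nabla u_i}\vol_{M_i}+2\pi\,\iota_{i\#}\big(\big|1-\abs{\xi_i\cdot e}\big|\,\vol_{\Sigma_i}\big)\,.
\end{equation*}
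By lower semicontinuity and Step 1,
\begin{equation*}
\abs{Dw}\le Z'\di x+C\,(1-\abs{\nu\cdot e})\,\vartheta\,\haus^n\llcorner S\,,\quad\text{for some $Z'\in L^2$}\,.
\end{equation*}
Comparing the densities of the two sides on $S$, we find that
\begin{equation}\label{eq:integer}
\Big|\exp\big(2\pi\sqrt{-1}\,\vartheta\abs{\nu\cdot e}\big)-1\Big|\le C\vartheta\,(1-\abs{\nu\cdot e})\qquad\text{$\haus^n$-a.e. on $S$}\,.
\end{equation}
At almost every $x\in S$, \eqref{eq:integer} holds for all $e$ in a countable dense subset of the sphere. Letting $e\to\nu(x)$, we conclude that $\vartheta(x)\in\mathbb N$.
\end{proof}

\subsection{Proof of the $\eps$-regularity theorem}

With Theorem~\ref{thm:compactness} at our disposal, we can use the Euclidean density gap to propagate flatness across scales. This is the scheme followed for minimizers in \cite{MondinoSemola}.

\begin{proof}[Proof of Theorem~\ref{thm:allard}]
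Let $(M_i,p_i,\Sigma_i)$ satisfy the assumptions with $\delta_i\downarrow0$. Let $x_i\in\iota_i(\Sigma_i)\cap B_1(p_i)$ and $r_i\in(0,1/2]$. It suffices to show that, along a subsequence, (i) and (ii) hold in $B_{r_i}(x_i)$.
\medskip

\textbf{Step 1.} Scales bounded away from zero.

By Theorem~\ref{thm:compactness}, the $\Sigma_i$ subconverge to a stationary integral varifold in $B_2(0)$. Its support contains $0$, and its mass is at most $\omega_n2^n$. Hence it is a hyperplane of multiplicity one, see Subsection~\ref{subsec:varifolds}. This settles the case $\limsup r_i>0$.
\medskip

\textbf{Step 2.} An upper bound at all scales.

Fix $\eta\in(0,\eta_0)$. We claim that, for large $i$,
\begin{equation}\label{eq:upper}
\mu_i(B_r(x_i))<(1+\eta)\,\omega_nr^n\,,\quad\text{for all $r\in(0,1/2]$}\,.
\end{equation}
Suppose that this fails along a subsequence, and let $s_i$ be the supremum of the radii for which it fails. By Step 1, $s_i\to0$. Moreover $\mu_i(\overline B_{s_i}(x_i))\ge(1+\eta)\omega_ns_i^n$.

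We rescale the distances by $s_i^{-1}$. The ambient spaces, pointed at $x_i$, converge to $\R^N$. By the choice of $s_i$, the rescaled hypersurfaces have bounded area in each fixed ball. Theorem~\ref{thm:compactness} and a diagonal argument provide an entire stationary integral varifold in the limit. Its support contains $0$, and its mass in $B_r(0)$ is at most $(1+\eta)\omega_nr^n$ for every $r>1$.

By Subsection~\ref{subsec:varifolds}, this varifold is a hyperplane of multiplicity one. But its mass in $\overline B_1(0)$ is at least $(1+\eta)\omega_n$, a contradiction.
\medskip

\textbf{Step 3.} Small scales.

Assume that $r_i\to0$, and rescale by $r_i^{-1}$ at $x_i$. By \eqref{eq:upper} and the argument of Step 2, the rescaled hypersurfaces subconverge to a hyperplane of multiplicity one through the origin. The convergence holds both in the sense of measures and in the Kuratowski sense. This gives (i) and (ii) for large $i$.
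\end{proof}

\section{The gradient estimate for minimal graphs}\label{sec:graphs}

We follow Trudinger's proof of the Euclidean estimate, see \cite[Section 16.2]{GT}. The only step in that proof which is sensitive to more than the Ricci curvature is the mean value inequality, now provided by Corollary~\ref{cor:meanvalue}.

\begin{proof}[Proof of Theorem~\ref{thm:gradient}]
After scaling and adding a constant, we may assume that $R=4$ and $h(p)=0$. We may also assume that $L:=-\inf h$ is finite. Let $\Sigma$ be the graph of $h$ in $M:=X\times\R$. Write $B_r$ for the ball $B_r(p)\subset X$, and $V$ for the volume of $B_4$. Set
\begin{equation*}
W:=\sqrt{1+\abs{\nabla h}^2}\,,\qquad w:=\log W\,.
\end{equation*}
In the rest of the proof, gradients and integrals are taken on $\Sigma$, whose area element is $W\vol_X$.

The height function $z$ is harmonic on $\Sigma$, and $\abs{\nabla z}^2=1-W^{-2}$. Moreover $W^{-1}=\ip{\nu}{\partial_z}$ is a Jacobi field. Denoting by $A$ the second fundamental form, we get
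\begin{equation}\label{eq:jacobi}
\Delta_\Sigma w=\abs{\nabla w}^2+\abs{A}^2+\Ric(\nu,\nu)\ge\abs{\nabla w}^2-1\,.
\end{equation}
For $k=1,2,3$, let $\eta_k:X\to[0,1]$ be a $2$-Lipschitz function, equal to $1$ on $B_k$ and compactly supported in $B_{k+1}$. Then
\begin{equation}\label{eq:cutoff}
\abs{\ip{\nabla\eta_k}{\nabla z}}=\abs{\partial_\nu\eta_k}\,W^{-1}\le2W^{-1}\,.
\end{equation}

\textbf{Step 1.} Area bound.

We test $\Delta_\Sigma z=0$ with $\eta_3(2-z)_+$. By \eqref{eq:cutoff},
\begin{equation*}
\int_{\{z<2\}}\eta_3\abs{\nabla z}^2\le2(2+L)\int_\Sigma W^{-1}=2(2+L)V\,.
\end{equation*}
Since $\int_\Sigma W^{-2}\le V$, the part of $\Sigma$ in $B_3\times\{z<2\}$ has area at most $C(1+L)V$.
\medskip

\textbf{Step 2.} Integral bounds for $w$.

Let $\psi:=\eta_2\min\{1,(2-z)_+\}$, and let $D$ be the part of $\Sigma$ in $B_2\times\{z<1\}$. Testing \eqref{eq:jacobi} with $\psi^2$ and using Step 1, we obtain
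\begin{equation*}
\int_D\abs{\nabla w}^2\le C\int_\Sigma\big(\abs{\nabla\psi}^2+\psi^2\big)\le C(1+L)V\,.
\end{equation*}
Next we test $\Delta_\Sigma z=0$ with $w\,\eta_1\min\{2,(1-z)_+\}$. By \eqref{eq:cutoff} and the inequality $w\le W$,
\begin{equation*}
\int_{\{\abs{z}<1\}}w\,\eta_1\abs{\nabla z}^2\le C\int_D\big(\abs{\nabla w}+1\big)\le C(1+L)V\,.
\end{equation*}
As $wW^{-2}\le1$, it follows that
\begin{equation}\label{eq:wbound}
\int_{\Sigma\cap(B_1\times(-1,1))}(1+w)\le C(1+L)V\,.
\end{equation}

\textbf{Step 3.} Conclusion.

By \eqref{eq:jacobi}, $\Delta_\Sigma(1+w)\ge-(1+w)$. The unit ball of $M$ centred at $(p,0)$ is contained in $B_1\times(-1,1)$. It has volume at least $cV$, and the part of $\Sigma$ inside it is proper. Corollary~\ref{cor:meanvalue} and \eqref{eq:wbound} give $w(p)\le C(1+L)$, which proves \eqref{eq:gradient}.

Finally, assume that $\Ric\ge0$ and that $h$ is an entire solution with $h\ge-\alpha(1+\dist(\cdot,o))$, for some $\alpha>0$ and $o\in X$. We apply \eqref{eq:gradient} at an arbitrary point and let $R\to\infty$. This yields $\abs{\nabla h}\le e^{C(n)(1+\alpha)}$ on $X$.
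\end{proof}

\end{document}
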